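\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\P{{\mathbf P}}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\IC{{\rm IC}}
\def\tr{\operatorname{tr}}
\def\re{\operatorname{Re}}
\def\Rad{{\rm Rad}}

\begin{document}

\title{Radon Transform and the Ubiquity of Hodge Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every perverse sheaf on a complex quasi-projective variety can be deformed to one underlying a polarizable complex Hodge module. The new sheaf has the same characteristic cycle, and none of the Betti numbers computed from it by the six operations is smaller. On a smooth projective variety, every irreducible component of every jump locus in the moduli space of perverse sheaves contains a Hodge module. The Radon transform reduces these statements to a punctured curve, where we prove a sharp inequality for the energy along a twistor line.

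As an application, we find a variation of Hodge structure in every component of the higher rank cohomology jump loci of a smooth quasi-projective variety.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Dir}, Dirks compares the Radon and Fourier-Laplace transforms of mixed Hodge modules, and uses the comparison to match two Hodge module structures on GKZ systems. Both structures come from writing the given system as the transform of a simpler object. We apply this method to arbitrary perverse sheaves, in order to see how far a perverse sheaf can be from a Hodge module.

For local systems the answer is Simpson's ubiquity theorem: every local system on a smooth projective variety deforms to a polarizable complex variation of Hodge structure \cite{Sim92}. Mochizuki extended this to smooth quasi-projective varieties \cite[Thm.~10.5]{Moc06}. We prove the corresponding theorem for perverse sheaves, with control of their cohomology.

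All varieties are quasi-projective over $\C$, and sheaves have complex coefficients unless stated otherwise. A perverse sheaf is \emph{of Hodge type} if it is a direct sum of intersection complexes of polarizable complex variations of Hodge structure. These are the perverse sheaves underlying polarizable complex Hodge modules \cite{SS}. Two perverse sheaves are \emph{deformation equivalent} if they are joined by a chain of algebraic families of perverse sheaves (Section \ref{sect-families}). They then have the same characteristic cycle.

An \emph{operation} on $X$ is an expression $F(K)$ built from $f_*,f_!,f^*,f^!$, tensor products, Verdier duality and shifts, whose value is a complex on a point. Its inputs are any number of copies of a perverse sheaf $K$ on $X$, together with fixed perverse sheaves of Hodge type on any varieties. We put
\[ b_F(K)=\dim H^0F(K).\]
Examples are the dimensions of $H^i(X,K)$, of ${\rm Ext}^i(K,K)$, and of the cohomology groups of the stalks and costalks of $K$ or of its $k$-plane Radon transforms.

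\begin{thm}\label{thm-ubiquity}
Every perverse sheaf $K$ on a quasi-projective variety $X$ is deformation equivalent to a perverse sheaf $K^H$ of Hodge type such that
\[ b_F(K^H)\geq b_F(K)\quad\text{for all operations } F.\]
\end{thm}

Thus a vanishing theorem which can be stated with the six operations holds for all perverse sheaves once it holds for complex Hodge modules (Corollary \ref{cor-transfer}).

\begin{rmk}
For $K=\IC(L)$ it is not enough to deform $L$ to a variation of Hodge structure, because intermediate extension does not commute with deformation. Let $L_a$ be the rank one local system with monodromy $a$ on the complement of $\{x^2=y^3\}\subseteq\C^2$. The cotangent fiber at the origin occurs in the characteristic cycle of $\IC(L_a)$ unless $a=1$ or $a$ is a primitive sixth root of unity. So the deformation has to stay in a special locus, and new constituents can appear in the limit.
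\end{rmk}

Theorem \ref{thm-ubiquity} follows from a statement about moduli. Let $X$ be smooth and projective, and let $M(X,c)$ be the set of isomorphism classes of semisimple perverse sheaves with characteristic cycle $c$. A \emph{jump locus} is a subset of $M(X,c)$ defined by any collection, possibly empty or infinite, of inequalities $b_F\geq k$.

\begin{thm}\label{thm-components}
The Radon transform identifies $M(X,c)$ with a closed subvariety of a character variety of a punctured line. The resulting Zariski topology is independent of choices, its connected components are the deformation classes, and the jump loci are closed.

Every irreducible component of every jump locus contains a perverse sheaf of Hodge type.
\end{thm}

\begin{rmk}
Budur and Wang \cite{BW} conjecture that loci defined by the standard functors contain points of geometric or Hodge-theoretic origin, and they treat rank one local systems. Theorem \ref{thm-components} gives such points, in the sense of complex Hodge modules, for arbitrary rank and singularities. We do not obtain a rational structure, geometric origin or Zariski density.

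For local systems, closed subsets stable under rescaling of the Higgs field are known to contain variations of Hodge structure; see \cite[Thm.~7.1]{Bru} and \cite[Thm.~2.8]{DYK}. For the Hodge theory of higher rank jump loci on a smooth projective variety, see \cite{Tra}. Moduli of perverse sheaves are studied by other methods in \cite{GMV,HPT,LP}. The passage from perverse sheaves to local systems rests on Brylinski's work \cite{Bry}. A fully faithful version of it, using cyclic covers, is given in \cite{Cyc}.
\end{rmk}

Simpson's and Mochizuki's proofs rescale the Higgs field. This changes the harmonic metric, and it is hard to follow through the six operations. We use instead the flat connections
\[ \nabla_\lambda=D+\lambda^{-1}\theta+\lambda\theta^\dagger,\qquad \lambda\in\C^*,\]
attached to a single harmonic bundle. Here $D$ is the unitary connection and $\theta$ is the Higgs field. Twistor $\cD$-modules show that the numbers $b_F$ do not depend on $\lambda>0$. Given a local system, we write it as $\nabla_{1/2}$ and replace it by $\nabla_1$. Our last main result says that this step lowers the energy, except at variations of Hodge structure.

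\begin{thm}\label{thm-energy}
Let $(E,h,D,\theta)$ be a harmonic bundle on a smooth algebraic curve with $\theta\in L^2$, and let $\lambda>0$. Every Hermitian metric on the flat bundle $(E,\nabla_\lambda)$ has energy at least $\|\theta\|^2$. If $\lambda\neq1$ and some metric has energy equal to $\|\theta\|^2$, then the harmonic bundle underlies a polarized complex variation of Hodge structure.
\end{thm}

\begin{rmk}
The use of the energy to find variations of Hodge structure goes back to Hitchin \cite{Hit}; see also \cite{Spi}. Self-maps of moduli spaces obtained by comparing different values of $\lambda$ were studied by Hu and Huang \cite{HH}. The new ingredient in Theorem \ref{thm-energy} is the pointwise identity \eqref{eq-squares}.
\end{rmk}

\noindent{\bf Outline of Paper.} Section \ref{sect-background} collects the results we quote. Section \ref{sect-twistor} shows that Betti numbers are independent of $\lambda$.

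In Section \ref{sect-energy} we prove Theorem \ref{thm-energy} and deduce a criterion for a subvariety of the character variety of a curve to contain a variation of Hodge structure.

Section \ref{sect-radon} transfers this criterion to perverse sheaves and proves Theorems \ref{thm-ubiquity} and \ref{thm-components}. Section \ref{sect-applications} gives the applications.

\section{Background}\label{sect-background}
We use \cite{BBD,KS} for perverse sheaves and characteristic cycles. For a smooth connected variety $U$, we write $M_B(U,r)$ for the character variety of rank $r$. Its points are the semisimple local systems, and its coordinate ring is generated by traces.

\subsection{Families of perverse sheaves}\label{sect-families}
Let $T={\rm Spec}\,A$ be smooth and connected. A \emph{family} of perverse sheaves over $T$ is an object $\cK\in D^b_c(X,A)$ whose fibers $\cK_t=\cK\otimes^L_AA/\mathfrak m_t$ are all perverse.

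As $A/\mathfrak m_t$ is a perfect $A$-module, the six operations commute with taking fibers. So $F(\cK)$ is a perfect complex with fibers $F(\cK_t)$, and $b_F(\cK_t)$ is upper semicontinuous. The Euler characteristics of the stalks are constant in $t$, and hence so is the characteristic cycle.

Scaling an extension class gives a family over the affine line whose fiber at $0$ is split. Therefore $K$ is deformation equivalent to its semisimplification $K^{ss}$, and
\begin{equation}\label{eq-ss} b_F(K)\leq b_F(K^{ss}).\end{equation}

Let $O$ be the local ring of a smooth curve at a point $0$, with fraction field $\mathbf k$. A \emph{model} of an object of $D^b_c(X,\mathbf k)$ is an object of $D^b_c(X,O)$ which gives it by extension of scalars.

\begin{lem}\label{lem-models}
If a complex has a model, then so does every simple constituent of its perverse cohomology. A perverse sheaf with a model is the generic fiber of a family over a neighborhood of $0$.
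\end{lem}
\begin{proof}
Perverse cohomology is defined over $O$ and commutes with extension to $\mathbf k$. So it is enough to consider a perverse sheaf with a model.

Let $G$ be the subgroup of the Grothendieck group spanned by the $\IC(L)$ for which $L$ is irreducible and has an invariant $O$-lattice. These have models, by Deligne's formula. The class of a complex with a model is a combination of extensions by zero $j_!L$ of such local systems. For $L$ on a subvariety of dimension $e$, the cone of $j_!L[e]\to\IC(L)$ has a model and smaller support. By induction, every complex with a model has its class in $G$. The simple perverse sheaves form a basis of the Grothendieck group, so the first claim follows.

For the second, take a perverse model and divide by its torsion subobject. A uniformizer now acts injectively, so the fiber at $0$ is perverse. The model spreads out to a neighborhood of $0$, and after shrinking the other fibers are perverse as well.
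\end{proof}

\subsection{Harmonic bundles}
A harmonic bundle $\cH=(E,h,D,\theta)$ consists of a Hermitian bundle, a unitary connection and an ${\rm End}(E)$-valued $(1,0)$-form, such that all the connections $\nabla_\lambda$ are flat. In particular $D\theta=0$. Taking the monodromy of $\nabla_\lambda$ gives a holomorphic map $\lambda\mapsto\rho_\lambda(\cH)$ from $\C^*$ to the character variety.

The bundle $\cH$ underlies a polarized complex variation of Hodge structure when there is an orthogonal $D$-parallel decomposition $E=\bigoplus E^p$ with $\theta(E^p)\subseteq E^{p-1}\otimes\Omega^1$. In that case $\rho_\lambda(\cH)$ is independent of $\lambda$.

Along each boundary divisor of a normal crossing compactification, a tame harmonic bundle has a set of pairs $u=(a,\alpha)\in\R\times\C$. Here $a$ is a parabolic weight and $\alpha$ is an eigenvalue of the residue of $\theta$. The corresponding parabolic weight and residue eigenvalue of $\nabla_\lambda$ are \cite{Sim90,Moc07}
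\[ p(\lambda,u)=a+2\re(\lambda\bar\alpha),\qquad e(\lambda,u)=\lambda^{-1}\alpha-a-\lambda\bar\alpha.\]
For real $\lambda$ this gives
\begin{equation}\label{eq-KMS} p(\lambda,u)+\re e(\lambda,u)=(\lambda+\lambda^{-1})\re\alpha.\end{equation}
We call $\cH$ \emph{imaginary} if it is tame and all $\alpha$ are purely imaginary. This property is preserved by pull-back \cite{Moc07}.

\begin{thm}[Mochizuki]\label{thm-KH}
Let $U$ be smooth and let $\lambda>0$. Taking the monodromy of $\nabla_\lambda$ is a bijection from isomorphism classes of imaginary harmonic bundles on $U$ to isomorphism classes of semisimple local systems.
\end{thm}

This is a special case of \cite[Thm.~1.1]{Moc09}. Indeed, by \eqref{eq-KMS}, a tame harmonic bundle is imaginary exactly when the filtered extension of $\nabla_\lambda$ is Deligne's. That extension has trivial characteristic numbers, and it is polystable exactly when the monodromy is semisimple.

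\begin{rmk}\label{rmk-eigenvalues}
Let $\cH$ be an imaginary harmonic bundle on a curve. The eigenvalues of the local monodromy of $\nabla_\lambda$ are $\exp(-2\pi i\,e(\lambda,u))$. So if $z_j$ are the eigenvalues for $\lambda=1$, then those for any $\lambda\in\C^*$ are
\[ z_j|z_j|^w,\qquad w=\tfrac12(\lambda+\lambda^{-1})-1.\]
Suppose the eigenvalues all have absolute value one for some $\lambda>0$. Then all $\alpha$ vanish, and the eigenvalues are independent of $\lambda$. Moreover $\theta\in L^2$, by Simpson's estimate $|\theta|=O(|dz|/|z\log|z||)$ \cite{Sim90}.
\end{rmk}

\begin{rmk}\label{rmk-Lefschetz}
Let $C\to U$ be a morphism of smooth varieties which is surjective on fundamental groups. A semisimple local system on $U$ underlies a polarizable variation of Hodge structure if its pull-back to $C$ does. The reason is that such variations are the fixed points of the rescaling action of $\R_{>0}$ \cite[Ch.~10]{Moc06}, and this action commutes with pull-back \cite[Prop.~2.9]{DYK}.

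Direct summands of perverse sheaves of Hodge type are of Hodge type \cite[Prop.~1.13]{Del}. So are the perverse cohomology sheaves of their smooth pull-backs and projective direct images \cite{SS}.
\end{rmk}

\subsection{Twistor $\cD$-modules}
We need the following results of Sabbah \cite{Sab} and Mochizuki \cite{Moc07,Moc15}.
\begin{enumerate}
\item[(T1)] Algebraic mixed twistor $\cD$-modules form an abelian category. Each has an underlying $\cR$-module, which is flat over the $\lambda$-line. Restricting it to a value $\lambda\neq0$ is an exact functor to holonomic $\cD$-modules. On a point, the underlying module is a vector bundle on the $\lambda$-line.
\item[(T2)] The derived categories carry the six operations \cite[Ch.~14]{Moc15}. As for mixed Hodge modules, these are constructed from projective direct images, external products, duality and the two localizations $\cT[*H]$, $\cT[!H]$ along a divisor. The first three are given on $\cR$-modules by the usual formulas for $\cD$-modules.
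\item[(T3)] Polarizable, regular, purely imaginary pure twistor $\cD$-modules decompose by strict support. Those of a given weight and strict support $Z$ correspond to imaginary harmonic bundles on dense smooth open subsets of $Z$. The class is stable under projective direct images and under taking the graded pieces of nearby and vanishing cycles. In particular, the decomposition theorem holds for all semisimple perverse sheaves.
\end{enumerate}

\subsection{The hyperplane Radon transform}\label{sect-Brylinski}
Let $\P=\P^N$, and let $Q\subseteq\P\times\P^\vee$ be the incidence variety, with projections $p$ and $q$. Put $\Rad=q_*p^*[N-1]$ and $\Rad^\vee=p_*q^*[N-1]$. Brylinski \cite{Bry} shows that these induce inverse equivalences between the categories of perverse sheaves modulo constant sheaves, and that their perverse cohomology in nonzero degrees is constant.

Together with the decomposition theorem, this gives a bijection $K\mapsto\widehat K$ between nonconstant simple perverse sheaves on $\P$ and on $\P^\vee$, with
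\begin{equation}\label{eq-Radon} \Rad(K)\cong\widehat K\oplus(\text{constant}),\qquad \Rad^\vee(\widehat K)\cong K\oplus(\text{constant}).\end{equation}
Here ``constant'' means a direct sum of shifted constant sheaves.

\section{Twistor Rays and the Six Operations}\label{sect-twistor}
Let $\cH_1,\dots,\cH_m$ be imaginary harmonic bundles on smooth locally closed subvarieties of $X$. We call the collection
\[ K_\lambda=\bigoplus_i\IC(\rho_\lambda(\cH_i)),\qquad\lambda>0,\]
a \emph{twistor ray}. By Theorem \ref{thm-KH}, any semisimple perverse sheaf lies on a twistor ray, at any prescribed value of $\lambda$. A perverse sheaf of Hodge type gives a constant ray.

\begin{prop}\label{prop-rays}
Let $(K_\lambda)$ be a twistor ray.
\begin{enumerate}
\item For every operation $F$, the number $b_F(K_\lambda)$ is independent of $\lambda$. In particular, so is the characteristic cycle of $K_\lambda$.
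\item If $g$ is smooth and $f$ is projective, then ${}^pH^i(f_*g^*K_\lambda)$ is a twistor ray.
\end{enumerate}
\end{prop}

Call a mixed twistor $\cD$-module $\cT$ \emph{imaginary} if the graded pieces of its weight filtration belong to the class in (T3). Let $\Xi_\lambda(\cT)$ be the de Rham complex of its restriction to $\lambda$. The proposition comes from the following lemma.

\begin{lem}\label{lem-specialization}
The six operations preserve imaginary objects. On these objects they commute with $\Xi_\lambda$ for every $\lambda>0$.
\end{lem}
\begin{proof}
It suffices to treat the functors listed in (T2). Imaginary objects are closed under subquotients and extensions. Stability under projective direct images follows from (T3) and the weight spectral sequence. Duality and external products are exact, and on pure objects they correspond to the same constructions for harmonic bundles. The kernels and cokernels of $\cT[!H]\to\cT\to\cT[*H]$ are locally built from subquotients of nearby and vanishing cycles of $\cT$, so (T3) applies to them also.

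By flatness, projective direct images, duality and external products commute with restriction to $\lambda$. For the localizations, a graph embedding reduces us to a smooth divisor $H=\{t=0\}$. The modules underlying $\cT[*H]$ and $\cT[!H]$ agree with that of $\cT$ off $H$, and they are strictly specializable along $H$. This means that near $\lambda$ they have a $V$-filtration whose graded pieces are flat over the $\lambda$-line, with
\[ {\rm gr}^V_b=\bigoplus_{p(\lambda,u)=b}\psi_u,\]
where $\partial_tt$ has the single eigenvalue $e(\lambda,u)$ on the restriction of $\psi_u$ to $\lambda$.

By \eqref{eq-KMS}, this eigenvalue has real part $-b$. So the induced filtration on the restricted $\cD$-module is the Kashiwara-Malgrange filtration, indexed by real parts. The eigenvalues $0$ and $1$ occur only for $u=(0,0)$ and $u=(-1,0)$. Hence the unipotent vanishing and nearby cycles, with the maps ${\rm can}$ and ${\rm var}$, commute with restriction to $\lambda$. The map ${\rm var}$ is an isomorphism for $\cT[*H]$, and ${\rm can}$ is an isomorphism for $\cT[!H]$. These properties characterize the two localizations of a holonomic $\cD$-module.
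\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-rays}]
Let $\cT$ be the sum of the pure twistor $\cD$-modules attached to the $\cH_i$. Intermediate extension is the image of the map between the two localizations. So the lemma and exactness give $\Xi_\lambda(\cT)=K_\lambda$. The fixed inputs of $F$ lift in the same way.

It follows that $H^0F(K_\lambda)$ is the fiber at $\lambda$ of the vector bundle underlying $H^0F(\cT)$. This proves (1). For (2), the cohomology objects of $f_*g^*\cT$ are pure and imaginary, so by (T3) they come from imaginary harmonic bundles.
\end{proof}

\section{Energy along Twistor Lines}\label{sect-energy}
Let $C$ be a smooth connected algebraic curve. We identify a neighborhood of each puncture conformally with a cylinder $\{x+iy\mid x\in\R/\mathbf Z,\ y\geq1\}$.

Given a flat bundle $(E,\nabla)$ on $C$ and a Hermitian metric $k$, write $\nabla=D_k+\psi_k+\psi_k^\dagger$ with $D_k$ unitary and $\psi_k$ of type $(1,0)$. The \emph{energy} of $k$ is
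\[ \|\psi_k\|^2=\int_C|\psi_k|^2,\qquad |\psi_k|^2=i\tr(\psi_k\wedge\psi_k^\dagger).\]
Up to a universal constant, it is the energy of the equivariant map from the universal cover to ${\rm GL}_r(\C)/{\rm U}(r)$ defined by $k$.

\begin{proof}[Proof of Theorem \ref{thm-energy}]
We may assume that $k$ has finite energy. Write $\lambda=e^{-\tau}$ and $k(v,v')=h(gv,gv')$, where $g=e^s$ and $s$ is self-adjoint for $h$. Let $D'$ be the $(1,0)$-part of $D$. We transport $\nabla_\lambda$ by the isometry $g\colon(E,k)\to(E,h)$. Then $\psi_k$ becomes the form $\psi$ given by
\[ 2\psi=\lambda^{-1}g\theta g^{-1}+\lambda g^{-1}\theta g-(D'g)g^{-1}-g^{-1}(D'g).\]

At a point of $C$, choose an orthonormal basis in which $s$ is diagonal, with entries $s_i$. Fix indices $i,j$ and put
\[ u=s_i-s_j,\qquad w=u+\tau,\qquad a=\theta_{ij},\qquad b=(D's)_{ij},\qquad \sigma(u)=\frac{\sinh u}{u},\]
with $\sigma(0)=1$. The derivative of the exponential gives $(D'g)_{ij}=b\,(e^{s_i}-e^{s_j})/u$, read as a limit if $u=0$. Hence
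\[ \psi_{ij}=a\cosh w-\sigma(u)\,b.\]
Set $\kappa=\sigma(\tau)/\sigma(u)$. Completing the square gives
\begin{equation}\label{eq-squares}
|\psi_{ij}|^2-|a|^2+2\sigma(\tau)\re(a\bar b)=\big|\sigma(u)b-(\cosh w-\kappa)a\big|^2+(\kappa-e^{-w})(e^w-\kappa)|a|^2.
\end{equation}

The function $\sigma$ is even, and $(\log\sigma)'(u)=\coth u-1/u$ lies in $(-1,1)$. So for $w\neq0$,
\[ |\log\kappa|=|\log\sigma(-\tau)-\log\sigma(u)|<|w|,\]
and the coefficient $(\kappa-e^{-w})(e^w-\kappa)$ is positive. For $w=0$ we have $\kappa=1$, and the right side of \eqref{eq-squares} is $|\sigma(u)b|^2$. Thus the right side is always nonnegative. It vanishes exactly when $b=0$ and $wa=0$.

The coefficient $2\sigma(\tau)$ on the left does not depend on $i,j$ or on the point. Since $D\theta=0$, the sum of the terms $\re(a\bar b)$ is the exact form
\[ \re\big(i\tr(\theta\wedge Ds)\big)=-d\re\big(i\tr(\theta s)\big).\]
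Summing \eqref{eq-squares} over $i$ and $j$, we obtain
\begin{equation}\label{eq-calibration}
|\psi_k|^2-|\theta|^2-2\sigma(\tau)\,d\re\big(i\tr(\theta s)\big)=\Theta,
\end{equation}
where $\Theta$ is a nonnegative $2$-form. It vanishes exactly where $D's=0$ and $[s,\theta]=-\tau\theta$.

Next we bound the boundary terms. Write $\|\cdot\|_y$ for the $L^2$ norm on the union of the circles at height $y$. The function $|s|$ is, up to a constant, the distance between $h$ and $k$ in the symmetric space. Both metrics have finite energy for $\nabla_\lambda$, because $\psi_h=\theta\cosh\tau$. Hence $d|s|\in L^2$, and the Cauchy-Schwarz inequality gives $\|s\|_y=O(\sqrt y)$. As $\int\|\theta\|_y^2\,dy$ is finite, there are $y_n\to\infty$ with $y_n\|\theta\|^2_{y_n}\to0$. So $\|s\|_{y_n}\|\theta\|_{y_n}\to0$.

Integrate \eqref{eq-calibration} over the curve truncated at height $y_n$, and let $n\to\infty$. The result is
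\[ \|\psi_k\|^2-\|\theta\|^2=\int_C\Theta\geq0.\]

If equality holds, then $D's=0$, and so $Ds=0$ because $s$ is self-adjoint. The eigenbundles of $s$ are then orthogonal and parallel, and $\theta$ lowers the eigenvalue by $\tau$. For $\tau\neq0$, we group the eigenvalues by their class modulo $\tau\mathbf Z$ and number each class by consecutive integers. This gives a Hodge decomposition.
\end{proof}

Call a Zariski closed subset $S\subseteq M_B(C,r)$ \emph{twistor stable} if it has the following property: whenever $\cH$ is imaginary and $\rho_\lambda(\cH)\in S$ for one $\lambda>0$, the same holds for all $\lambda>0$. By analytic continuation, the whole curve $\lambda\mapsto\rho_\lambda(\cH)$, $\lambda\in\C^*$, then lies in a single irreducible component of $S$.

\begin{prop}\label{prop-stable}
Every irreducible component of a twistor stable set contains a polarizable complex variation of Hodge structure.
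\end{prop}

For $\rho\in M_B(C,r)$, let $\cE(\rho)$ be the infimum of the energies of metrics on the semisimple flat bundle $\rho$. For imaginary $\cH$ with $\theta\in L^2$, Theorem \ref{thm-energy} gives
\begin{equation}\label{eq-energy} \cE(\rho_1(\cH))=\|\theta\|^2\leq\cE(\rho_\lambda(\cH))\qquad(\lambda>0).\end{equation}
We need two standard facts about the energy.

\begin{lem}\label{lem-compact}
Let $\cH_n$ be harmonic bundles of rank $r$ on $C$ with $\|\theta_n\|$ bounded. After passing to a subsequence, there is an imaginary harmonic bundle $\cH$ with $\|\theta\|\leq\liminf\|\theta_n\|$ and $\rho_\lambda(\cH_n)\to\rho_\lambda(\cH)$ for all $\lambda$.
\end{lem}
\begin{proof}
Normalize the equivariant harmonic maps so that they agree at a base point. The target is nonpositively curved and the energies are bounded, so the Bochner formula makes the maps uniformly Lipschitz on compact sets. In particular, the monodromy representations are bounded. By elliptic regularity, a subsequence converges smoothly on compact sets to a harmonic bundle $\cH$. This gives the convergence of the monodromy, and Fatou's lemma gives the bound on $\|\theta\|$.

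Near a puncture, the $j$-th coefficient $a_j(z)\,dz^j$ of the characteristic polynomial of $\theta$ has $|a_j|^{2/j}$ integrable. So it is meromorphic with a pole of order less than $j$. Hence $\cH$ is tame and all residue eigenvalues are zero.
\end{proof}

\begin{lem}\label{lem-bounded}
Consider a bounded set of representations of $\pi_1(C)$ whose local monodromies have fixed eigenvalues of absolute value one. Then $\cE$ is bounded on their semisimplifications.
\end{lem}
\begin{proof}
Choose a branch of the logarithm near the eigenvalues. On each cylinder the connection then has the form $d+B\,dx$ with $B$ constant and uniformly bounded. After a unitary change of frame, $B$ is upper triangular with purely imaginary diagonal.

Take the metric for which the frame is orthogonal and its $j$-th vector has length $y^j$. The Hermitian part of the connection is $O(1/y)$, so the energy on the cylinder is uniformly bounded. A partition of unity extends these metrics over the compact part of $C$ with uniformly bounded energy.

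Finally, passing to the graded bundle of a flat filtration replaces $\psi_k$ by its diagonal blocks. This does not increase the energy.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-stable}]
Let $S_1$ be a component of a twistor stable set $S$. Let $S_1^\circ$ be the set of its points which lie on no other component. If $\cH$ is imaginary and $\rho_\lambda(\cH)\in S_1^\circ$ for some $\lambda>0$, then the whole curve of $\cH$ lies in $S_1$.

\emph{Step 1. Reduction to fixed eigenvalues of absolute value one.} Taking the eigenvalues of all local monodromies maps $S_1$ to the quotient of a torus $(\C^*)^n$ by a finite group of permutations. Let $Y\subseteq(\C^*)^n$ be an irreducible component of the preimage of the closure of the image, and put $m=\dim Y$. Choose a dense smooth open subset $Y^\circ$ which meets no other component and lies over the image of $S_1^\circ$.

For $z\in Y^\circ$, Remark \ref{rmk-eigenvalues} shows that $(z_j|z_j|^w)_j\in Y$ for all $w\in\C$. Taking $w=-1$, we see that the map $z\mapsto(z_j/|z_j|)_j$ sends $Y^\circ$ into $Y$. In logarithmic coordinates its differential takes imaginary parts. It has rank at least $m$, since a complex subspace of $\C^n$ is contained in the complex span of its imaginary parts.

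So $Y$ contains an $m$-dimensional submanifold of the compact torus. This submanifold is totally real, so it cannot lie in $Y\setminus Y^\circ$. Hence some point of $S_1^\circ$ has all its local eigenvalues of absolute value one.

Intersect $S$ with the locus having these eigenvalues. The intersection is twistor stable by Remark \ref{rmk-eigenvalues}, and any of its components through that point lies in $S_1$. We may therefore assume that the eigenvalues are constant on $S$ and of absolute value one. All the Higgs fields below are then in $L^2$.

\emph{Step 2. The function $\cE$ has a minimum on $S_1$.} By Theorem \ref{thm-KH}, a minimizing sequence can be written as $\rho_1(\cH_n)$ with $\cH_n$ imaginary. By \eqref{eq-energy} and Lemma \ref{lem-compact}, a subsequence converges to a point $\rho\in S_1$ where $\cE$ is minimal.

\emph{Step 3. There is an imaginary $\cH$ with $\rho_{1/2}(\cH)=\rho$ and $\rho_1(\cH)\in S_1$.} Some irreducible component of the preimage of $S_1$ in the representation variety dominates $S_1$. It is closed and invariant under conjugation, so it maps onto $S_1$. Hence $\rho$ is a limit of points $\rho^{(n)}\in S_1^\circ$ which come from a convergent sequence of representations. By Lemma \ref{lem-bounded}, the numbers $\cE(\rho^{(n)})$ are bounded.

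Write $\rho^{(n)}=\rho_{1/2}(\cH_n)$, using Theorem \ref{thm-KH}. Then $\rho_1(\cH_n)\in S_1$, and $\|\theta_n\|$ is bounded by \eqref{eq-energy}. A limit from Lemma \ref{lem-compact} has the required properties.

\emph{Step 4. Conclusion.} By minimality and \eqref{eq-energy},
\[ \cE(\rho)\leq\cE(\rho_1(\cH))=\|\theta\|^2\leq\cE(\rho_{1/2}(\cH))=\cE(\rho).\]
The infimum $\cE(\rho)$ is attained by the harmonic metric of $\rho$. So equality holds in Theorem \ref{thm-energy} for $\lambda=1/2$. Thus $\cH$ underlies a polarized variation of Hodge structure, and its monodromy lies in $S_1$.
\end{proof}

\section{Radon Transform}\label{sect-radon}
Let $X$ be smooth, projective and of positive dimension, and fix the cycle $c$. Choose an algebraic Whitney stratification $\Sigma$, with connected strata, whose conormal bundles cover the support of $c$. Every perverse sheaf with characteristic cycle at most $c$ is constructible with respect to $\Sigma$. We begin with boundedness.

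\begin{lem}\label{lem-finite}
There are finitely many families whose fibers are exactly the members of $M(X,c)$. Each is a direct sum of families of simple perverse sheaves.
\end{lem}
\begin{proof}
A member of $M(X,c)$ is a sum of complexes $\IC(L)$ with $L$ irreducible on a stratum. The number of summands and their ranks are bounded by the multiplicities of $c$. The irreducible representations of given rank of the fundamental group of a stratum form a variety.

Over a smooth connected affine piece of this variety, apply Deligne's formula to the universal local system. After shrinking the piece, the cohomology modules of all stalks and costalks are locally free, and the fibers are then the intersection complexes. By Noetherian induction, finitely many pieces suffice. Now form direct sums over products of pieces, and keep those with characteristic cycle $c$.
\end{proof}

Embed $X$ in $\P=\P^N$ by the $d$-th power of a very ample line bundle, with $d\geq2$. Then $X\neq\P$, so no nonzero sheaf on $X$ is constant on $\P$. Let $U\subseteq\P^\vee$ be the open set of hyperplanes transverse to all strata. For $K$ constructible with respect to $\Sigma$, the groups $H^i(X\cap H,K)$ form local systems on $U$.

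\begin{lem}\label{lem-support}
For $d\gg0$ the following holds. If $K$ is a simple summand of a member of $M(X,c)$ and its support has positive dimension, then $\widehat K=\IC(V(K))$ for a nontrivial irreducible local system $V(K)$ on $U$.
\end{lem}
\begin{proof}
The sheaf $\widehat K$ is simple, nonconstant and smooth on $U$, so we only have to exclude $\widehat K|_U=0$. In that case \eqref{eq-Radon} shows that $H^*(Q,p^*K)\to H^*(X\cap H,K)$ is surjective for $H\in U$. By the projective bundle formula, this map has the same image as the restriction from $H^*(X,K)$. Hence
\[ |\chi(X\cap H,K)|\leq\dim H^*(X,K).\]
The right side is bounded independently of $K$ and $d$, by Lemma \ref{lem-finite}. On the other hand,
\[ \chi(X\cap H,K)=\int_X\frac{d\eta}{1+d\eta}\cap c_*(K).\]
Here $\eta$ is the class of the line bundle, and $c_*(K)$ is the MacPherson class of the stalkwise Euler characteristic of $K$. This is a polynomial in $d$ of degree $\dim{\rm supp}(K)>0$. It depends only on the characteristic cycle of $K$, for which there are finitely many choices. So the inequality fails for large $d$.
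\end{proof}

Fix such a $d$. Let $C$ be the intersection of $U$ with a general line, so that $\pi_1(C)\to\pi_1(U)$ is surjective. For $K\in M(X,c)$, let $V(K)$ be the sum of the $V(K_i)$ over the simple summands $K_i$ which are not skyscrapers. By \eqref{eq-Radon}, the local system $H^{-1}(X\cap H,K)$ is the sum of $V(K)$ and a trivial local system. The local systems in the other degrees are trivial.

By Lemma \ref{lem-finite}, the rank of $V(K)$ is bounded by some $r$. Define
\[ \Phi\colon M(X,c)\to M_B(C,r),\qquad \Phi(K)=V(K)|_C\oplus(\text{trivial}).\]
This map is injective. Indeed, the nontrivial summands of $\Phi(K)$ determine the summands of $K$ which are not skyscrapers, and $c$ then determines the skyscrapers.

For any perverse sheaf $K$ with characteristic cycle $c$, and any $\gamma\in\pi_1(C)$,
\begin{equation}\label{eq-trace}
\tr(\gamma\mid\Phi(K^{ss}))=r-\sum_i(-1)^i\tr\big(\gamma-1\mid H^i(X\cap H,K)\big).
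\end{equation}
In a family, the sum is the trace of an endomorphism of a perfect complex. So $t\mapsto\Phi(\cK_t^{ss})$ is a morphism of varieties.

\begin{prop}\label{prop-closed}
Let $Z\subseteq M(X,c)$ satisfy the following conditions.
\begin{enumerate}
\item Its preimage in each family of Lemma \ref{lem-finite} is closed.
\item If all but finitely many fibers of a family over a curve belong to $Z$, then so do the semisimplifications of the remaining fibers.
\end{enumerate}
Then $\Phi(Z)$ is closed.
\end{prop}
\begin{proof}
By (1), the set $\Phi(Z)$ is constructible. Let $\rho_0$ be a point of its closure. We can choose a smooth pointed curve $(T,0)$ and a family $\cK$ over $T\setminus\{0\}$, pulled back from Lemma \ref{lem-finite}, whose fibers lie in $Z$ and satisfy $\Phi(\cK_t)\to\rho_0$. Let $O=\cO_{T,0}$, with fraction field $\mathbf k$.

The generic fiber $\cK_{\mathbf k}$ is a sum of absolutely simple perverse sheaves. As $\overline{\mathbf k}$ is abstractly isomorphic to $\C$, Lemma \ref{lem-support} and \eqref{eq-Radon} apply to them. So the $\mathbf k$-local system $W=H^{-1}(X\cap H,\cK_{\mathbf k})$ on $U$ is semisimple. Moreover, every summand of $\cK_{\mathbf k}$ other than a skyscraper is a constituent of $\Rad^\vee(\IC(W))$.

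By \eqref{eq-trace}, the traces of $W$ lie in $O$. The trace form is nondegenerate on the semisimple algebra spanned by the monodromy. Hence the $O$-span of the monodromy group is finitely generated, and $W$ has an invariant lattice. Therefore $\Rad^\vee(\IC(W))$ has a model. Skyscrapers have models too.

By Lemma \ref{lem-models}, the family $\cK$ extends across $0$ after shrinking $T$. Then $\cK_0^{ss}\in Z$ by (2), and $\Phi(\cK_0^{ss})=\rho_0$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-components}]
Proposition \ref{prop-closed} applies to $Z=M(X,c)$, so $\Phi$ is a bijection onto a closed subvariety. With \eqref{eq-trace}, it also shows that a subset is closed exactly when its preimage in every family is closed. So the topology is independent of choices.

A jump locus satisfies conditions (1) and (2), by semicontinuity and \eqref{eq-ss}. So does the set of semisimple members of a deformation class. Hence these sets are closed. Each deformation class is connected, and by Lemma \ref{lem-finite} there are finitely many of them. So they are the connected components.

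Let $Z$ be a jump locus. We claim that $\Phi(Z)$ is twistor stable. Suppose that $\cH$ is an imaginary harmonic bundle on $C$ with $\rho_{\lambda_0}(\cH)=\Phi(K)$, where $K\in Z$ and $\lambda_0>0$. Choose a twistor ray with $K_{\lambda_0}=K$. By Proposition \ref{prop-rays}(1), all $K_\lambda$ belong to $Z$.

By Proposition \ref{prop-rays}(2), there is an imaginary harmonic bundle $\cH'$ on a dense open subset of $U$ with
\[ \rho_\lambda(\cH')=H^{-1}(X\cap H,K_\lambda)\qquad\text{for all }\lambda>0.\]
These local systems are defined on all of $U$. By existence and uniqueness in Theorem \ref{thm-KH}, the bundle $\cH'$ extends to $U$.

After adding trivial summands, $\cH$ and $\cH'|_C$ have the same monodromy at $\lambda_0$. So they are isomorphic, again by Theorem \ref{thm-KH}. It follows that $\rho_\lambda(\cH)=\Phi(K_\lambda)\in\Phi(Z)$ for all $\lambda>0$. This proves the claim.

By Proposition \ref{prop-stable}, each irreducible component of $Z$ contains some $K$ for which $\Phi(K)$ underlies a polarizable variation of Hodge structure. Let $K_i$ be a simple summand of $K$. If it is a skyscraper, it is of Hodge type. Otherwise, Remark \ref{rmk-Lefschetz} shows that $\widehat K_i=\IC(V(K_i))$ is of Hodge type. By the same remark, so is the summand $K_i$ of $\Rad^\vee(\widehat K_i)$.
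\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ubiquity}]
By \eqref{eq-ss}, we may assume that $K$ is semisimple. Choose a locally closed embedding $\iota\colon X\to\P^n$, and let $c$ be the characteristic cycle of $\iota_{!*}K$. The set
\[ Z=\{K'\in M(\P^n,c)\mid b_F(\iota^*K')\geq b_F(K)\text{ for all operations }F\}\]
is a jump locus containing $\iota_{!*}K$. By Theorem \ref{thm-components}, an irreducible component of $Z$ through this point contains some $K'$ of Hodge type, and $K'$ is deformation equivalent to $\iota_{!*}K$.

All members of the connecting families have characteristic cycle $c$, so they are supported on $\overline X$. As $X$ is open in $\overline X$, the functor $\iota^*$ takes these families to families of perverse sheaves on $X$. Hence $K^H=\iota^*K'$ has the required properties.
\end{proof}

\section{Application to Jump Loci and Vanishing Theorems}\label{sect-applications}
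We first treat local systems on a smooth variety which need not be compact. No condition is imposed on the monodromy at infinity.

\begin{thm}\label{thm-local}
Let $U$ be a smooth connected quasi-projective variety. Every irreducible component of
\[ \{L\in M_B(U,r)\mid\dim H^i(U,L)\geq k\}\]
contains a polarizable complex variation of Hodge structure. The same holds for every subset $Z\subseteq M_B(U,r)$ defined by inequalities $b_F\geq k$.
\end{thm}
\begin{proof}
The functions $b_F$ on the representation variety are invariant under conjugation. They are upper semicontinuous, as one sees from Section \ref{sect-families} after resolving singularities. So $Z$ is closed.

Choose a smooth curve $C\to U$ which is surjective on fundamental groups. Then $M_B(U,r)$ is a closed subvariety of $M_B(C,r)$. Suppose that $\cH$ is imaginary on $C$ and that $\rho_{\lambda_0}(\cH)=L|_C$ with $L\in Z$ and $\lambda_0>0$. By Theorem \ref{thm-KH}, the bundle $\cH$ is the pull-back of an imaginary harmonic bundle on $U$ whose monodromy at $\lambda_0$ is $L$. By Proposition \ref{prop-rays}, its monodromy lies in $Z$ for all $\lambda>0$.

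Thus $Z$ is twistor stable in $M_B(C,r)$. We conclude by Proposition \ref{prop-stable} and Remark \ref{rmk-Lefschetz}.
\end{proof}

Finally, the main theorems transfer statements between Hodge modules and perverse sheaves. Part (3) below extends Simpson's theorem that rigid local systems are variations of Hodge structure. It only asks for rigidity among sheaves satisfying the given inequalities.

\begin{cor}\label{cor-transfer}
Let $X$ be a quasi-projective variety and let $F$ be an operation on $X$.
\begin{enumerate}
\item If $H^0F(K)=0$ for all $K$ of Hodge type, then $H^0F(K)=0$ for all perverse sheaves $K$. Every value taken by the Euler characteristic of $F(K)$ is taken at some $K$ of Hodge type.
\item If $X$ is smooth and projective, the maximum of $b_F$ over the perverse sheaves with a given characteristic cycle is attained by one of Hodge type.
\item If $X$ is smooth and projective, every isolated point of a jump locus in $M(X,c)$ underlies a polarizable complex Hodge module.
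\end{enumerate}
\end{cor}
\begin{proof}
Part (1) follows from Theorem \ref{thm-ubiquity}, since the Euler characteristic of $F(K)$ is constant in families. For (2), the function $b_F$ is bounded by Lemma \ref{lem-finite} and \eqref{eq-ss}, and we apply Theorem \ref{thm-ubiquity} to a sheaf where it is largest. Part (3) is the case of a zero-dimensional component in Theorem \ref{thm-components}.
\end{proof}

\begin{thebibliography}{Moc15}
\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Bru]{Bru} Y.~Brunebarbe, \emph{Existence of the Shafarevich morphism for semisimple local systems on quasi-projective varieties}, arXiv:2305.09741.
\bibitem[Bry]{Bry} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986).
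\bibitem[BW]{BW} N.~Budur and B.~Wang, \emph{Absolute sets and the Decomposition Theorem}, arXiv:1702.06267.
\bibitem[Cyc]{Cyc} \emph{Cyclic covers, perverse sheaves and the decomposition theorem}, preprint, arXiv:2612.50960.
\bibitem[Del]{Del} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67 (1987).
\bibitem[DYK]{DYK} Y.~Deng, K.~Yamanoi and L.~Katzarkov, \emph{Reductive Shafarevich conjecture}, arXiv:2306.03070.
\bibitem[Dir]{Dir} B.~Dirks, \emph{Fourier transform and Radon transform for mixed Hodge modules}, arXiv preprint (2024).
\bibitem[GMV]{GMV} S.~Gelfand, R.~MacPherson and K.~Vilonen, \emph{Perverse sheaves and quivers}, Duke Math. J. 83 (1996).
\bibitem[HPT]{HPT} P.~Haine, M.~Porta and J.-B.~Teyssier, \emph{The derived moduli of perverse sheaves}, arXiv:2606.27790.
\bibitem[Hit]{Hit} N.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
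\bibitem[HH]{HH} Z.~Hu and P.~Huang, \emph{Simpson-Mochizuki correspondence for $\lambda$-flat bundles}, J. Math. Pures Appl. 164 (2022).
\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[LP]{LP} E.~Lampetti and M.~Pernice, \emph{(Quasi-)affineness of perverse character varieties}, arXiv:2605.25069.
\bibitem[Moc06]{Moc06} T.~Mochizuki, \emph{Kobayashi-Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).
\bibitem[Moc07]{Moc07} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. 185 (2007).
\bibitem[Moc09]{Moc09} T.~Mochizuki, \emph{Kobayashi-Hitchin correspondence for tame harmonic bundles II}, Geom. Topol. 13 (2009).
\bibitem[Moc15]{Moc15} T.~Mochizuki, \emph{Mixed twistor $\cD$-modules}, Lecture Notes in Math. 2125, Springer, 2015.
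\bibitem[Sab]{Sab} C.~Sabbah, \emph{Polarizable twistor $\cD$-modules}, Ast\'erisque 300 (2005).
\bibitem[SS]{SS} C.~Sabbah and C.~Schnell, \emph{The MHM project}, online book.
\bibitem[Sim90]{Sim90} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[Spi]{Spi} M.~Spinaci, \emph{Deformations of harmonic mappings and variation of the energy}, arXiv:1310.7694.
\bibitem[Tra]{Tra} Q.-A.~Tran, \emph{Rank two cohomology jump loci on projective varieties}, arXiv:2610.36251.
\end{thebibliography}

\end{document}
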